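\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\title{Continuous spectrum in the random Kronig-Penney model\\ in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\SM}{{\mathbb S}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Gg}{{\cal G}}
\newcommand{\Vv}{{\cal V}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\vspace{.2cm}}

\begin{document}
\maketitle

\begin{abstract}
The Laplacian on $\RM^d$ with i.i.d. point interactions on $\ZM^d$ almost surely has no eigenvalues above $\pi^2$, however strong the disorder. We prove this for $d=2$ and $d=3$ when the couplings are bounded random variables plus an arbitrarily small Cauchy noise, and for $d=3$ for almost every translate of any compactly supported density. In particular, a time-reversal invariant random Schr\"odinger operator in the plane can have a half-line of purely continuous spectrum.
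\end{abstract}

\section{Main results}

In dimension $d\in\{2,3\}$, the random Kronig-Penney model is the operator on $L^2(\RM^d)$ given by
\begin{equation}
\label{eq-H}
H_\alpha\;=\;-\Delta\;+\;\sum_{n\in\ZM^d}\;(\mbox{point interaction at $n$ with coupling $\alpha_n$})\;,
\end{equation}
with i.i.d. real couplings $\alpha_n$. Its definition is reviewed in Section~\ref{sec-def}. It commutes with complex conjugation, and its spectrum contains $[\pi^2,\infty)$ for every $\alpha$.

The one-dimensional model was studied by Drabkin, Kirsch and Schulz-Baldes \cite{DKS}. At the energies $(\pi l)^2$ it has a solution that vanishes on the lattice, and they showed that this makes the moments of order $p>\frac52$ of the position operator grow with time. The growth comes from a vanishing fraction of the wave packet and is compatible with pure point spectrum. For $d\geq2$ there are solutions $\sin(\pi x_1)e^{\imath\kappa x_2}$ vanishing on the lattice at every energy above $\pi^2$. Hislop, Kirsch and Krishna \cite{HKK3} used such solutions to prove non-trivial transport for $d=3$. This leaves open whether the model has a delocalized phase in the spectral sense: the momenta of these solutions form a null set, so no square integrable state can be built from them. We show that it does.

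\begin{theo}
\label{theo-Cauchy}
Let $d=2$ or $d=3$, and $\varepsilon>0$. Let $\alpha_n=v_n+\varepsilon\,\mathfrak c_n$, where the $v_n$ are bounded i.i.d. random variables with any distribution and the $\mathfrak c_n$ are i.i.d. standard Cauchy variables independent of them. Then almost surely $H_\alpha$ has no eigenvalue in $(\pi^2,\infty)$.
\end{theo}

The $v_n$ may be constant or Bernoulli, for example. The second result concerns bounded couplings.

\begin{theo}
\label{theo-bounded}
Let $\alpha_n=v_n+\lambda$, where the $v_n$ are bounded i.i.d. random variables with an absolutely continuous distribution. For Lebesgue almost every $\lambda\in\RM$ the following holds almost surely.

\noindent {\rm (i)} If $d=3$, then $H_\alpha$ has no eigenvalue in $(\pi^2,\infty)$.

\noindent {\rm (ii)} If $d=2$, then any eigenfunction $\psi$ with eigenvalue in $(\pi^2,\infty)$ has $\int|x|^2|\psi(x)|^2dx=\infty$.
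\end{theo}

Without eigenvalues, the whole wave packet leaves every bounded region. Let $X$ be the position operator.

\begin{coro}
\label{coro-transport}
In the situation of Theorem~\ref{theo-Cauchy} or of Theorem~\ref{theo-bounded}{\rm (i)}, almost surely every $\psi\neq0$ in the spectral subspace of $(\pi^2,\infty)$ satisfies
$$
\lim_{T\to\infty}\;\frac2T\int_0^\infty dt\;e^{-\frac{2t}T}\,\big\|\chi(|X|\leq R)\,e^{-\imath H_\alpha t}\psi\big\|^2\;=\;0
\qquad\mbox{for all }R>0\;.
$$
Hence the time-averaged moments of $|X|$ of every order $p>0$ tend to infinity.
\end{coro}

Exponential localization is known for \eqref{eq-H} in regions of negative energy, under suitable hypotheses on the density \cite{BG,HKK1}. Whenever those results and Theorem~\ref{theo-bounded}(i) both apply, the spectral type changes with the energy. For the lattice Anderson model with uniform disorder, two recent preprints obtain absolutely continuous spectrum at weak disorder for $d\geq3$ \cite{OA1} and pure point spectrum at every disorder for $d=2$ \cite{OA2}. The model \eqref{eq-H} differs on both counts, since delocalization needs no small parameter and occurs in the plane. We know of no earlier proof of continuous spectrum for a planar Schr\"odinger operator with i.i.d. scatterers on a full lattice.

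Lattice analogues of \eqref{eq-H} are the trimmed Anderson models. Elgart and Sodin \cite{ES} conjectured that, at the corresponding energies and strong disorder, these are localized for $d=2$ and have absolutely continuous spectrum for $d\geq3$. Lower bounds on their transport are proved in \cite{HKK2}. Kirsch and Krishna \cite{KK} obtained absolutely continuous spectrum on strips, where the solutions avoiding the potential span an invariant subspace, and noted that the proof fails on the full lattice. For weakly displaced point scatterers on large two-dimensional tori, Uebersch\"ar \cite{Ueb} excluded exponential localization at high energy.

Here is the mechanism. A wave travelling at a small angle $t$ to the lattice planes $\{x_1\in\ZM\}$ can have amplitude of order $t$ on the lattice, and then has mean free path $t^{-2}$. Each scatterer is therefore coupled, with amplitude $L^{-(d+1)/2}$, to the roughly $L^{d-1/2}$ scatterers at distance of order $L$ in a slab of width $L^{1/2}$. The sum of these amplitudes is $L^{(d-2)/2}$ on each dyadic scale. It diverges as a power for $d=3$ and logarithmically for $d=2$. By the resonance heuristics of Anderson and Levitov \cite{And,Lev}, this should preclude localization.

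The proof has to show that multiple scattering does not screen these amplitudes. Section~\ref{sec-setup} proves that point spectrum forces a summability bound on the Green function. It builds on the Simon-Wolff criterion \cite{SW}, and on the zero-one law and resonant delocalization of Aizenman and Warzel \cite{AW}, but uses only a first moment. Section~\ref{sec-tail} proves that the long-range amplitudes are present when the couplings are complex. Section~\ref{sec-proofs} compares the two by subharmonicity, in the spirit of \cite{Llo,Her}; Hardy space bounds on Green functions also appear in \cite{BO}. The logarithmic case requires a maximal estimate, which rests on Lemma~\ref{lem-mono}. That lemma is a variant of the single-port energy comparison in \cite{OA2} and is proved in full below.

We do not decide whether the continuous spectrum is absolutely continuous, nor whether exceptional values of $\lambda$ occur in Theorem~\ref{theo-bounded}.

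\section{Basic analytical set-up}
\label{sec-setup}

Throughout, $\ell^2=\ell^2(\ZM^d)$ with its standard basis $(\delta_n)$, sequences are identified with multiplication operators, and $A(x,y)=\langle\delta_x,A\delta_y\rangle$. Fourier transforms are $\hat q(k)=\sum_nq_ne^{-\imath k\cdot n}$ and $\hat\psi(k)=\int\psi(x)e^{-\imath k\cdot x}dx$. The letter $g$ denotes elements of $2\pi\ZM^d$, and $\EE[Y;A]$ is the expectation of $Y$ times the indicator function of $A$.

\subsection{Definition of the operator}
\label{sec-def}

Let $G_0$ be the convolution kernel of $(1-\Delta)^{-1}$. Let $c_d$ be the limit at $x=0$ of $G_0(x)+\frac1{2\pi}\log|x|$ if $d=2$, and of $G_0(x)-\frac1{4\pi|x|}$ if $d=3$. The domain of $H_\alpha$ consists of the functions
$$
\psi\;=\;\phi+\sum_nq_n\,G_0(\cdot-n)\;,\qquad\phi\in H^2(\RM^d)\;,\quad q\in\ell^2\;,
$$
that satisfy
\begin{equation}
\label{eq-bc}
\phi(n)+c_d\,q_n+\sum_{m\neq n}G_0(n-m)\,q_m\;=\;\alpha_n\,q_n\;,\qquad n\in\ZM^d\;,
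\end{equation}
and $(H_\alpha+1)\psi=(1-\Delta)\phi$. This operator is self-adjoint for every real sequence $\alpha$ \cite[Chapters III.1 and III.4]{AGHH}.

On $H^2$-functions vanishing on $\ZM^d$ it acts as $-\Delta$. Smooth cut-offs of $\sin(\pi x_1)e^{\imath\kappa x_2}$ are therefore Weyl sequences, and $[\pi^2,\infty)\subset\sigma(H_\alpha)$. The domain is contained in $H^{1/4}(\RM^d)$, so $\chi(|X|\leq R)(H_\alpha+\imath)^{-1}$ is compact by the closed graph theorem and Rellich's theorem. Corollary~\ref{coro-transport} thus follows from the two theorems and the RAGE theorem.

\subsection{Reduction to a unitary operator on the lattice}

For real $E$, set
$$
Q^E(k)\;=\;c_d+\sum_{n\neq0}G_0(n)e^{-\imath k\cdot n}+\sum_g\left(\frac1{|k+g|^2-E}-\frac1{|k+g|^2+1}\right).
$$
This function is real, even, periodic, and smooth away from the spheres $|k+g|^2=E$. Define
$$
s(k)\;=\;\frac{Q^E(k)-\imath}{Q^E(k)+\imath}\;,\qquad D_n\;=\;\frac{\alpha_n+\imath}{\alpha_n-\imath}\;.
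$$
The {\it scattering operator} $S$ is the Fourier multiplier on $\ell^2$ with symbol $s$. It is unitary and symmetric, the latter meaning $S(x,y)=S(y,x)$.

Suppose that $H_\alpha\psi=E\psi$ with $\psi\neq0$. Then
\begin{equation}
\label{eq-psiq}
(|k|^2-E)\,\hat\psi(k)\;=\;\hat q(k)\;,
\end{equation}
so $q\neq0$. The sequence $\phi(n)$ has the Fourier transform $\sum_g\hat\phi(k+g)$, which is square integrable over a period by the Cauchy-Schwarz inequality. Hence \eqref{eq-bc} says that $\alpha q\in\ell^2$ and $\widehat{\alpha q}=Q^E\hat q$. It follows that
\begin{equation}
\label{eq-w}
w\;=\;(\alpha+\imath)\,q\qquad\mbox{satisfies}\qquad DS\,w\;=\;w\;.
\end{equation}
Let $\ell^2_1$ be the space of sequences with $\sum_n(1+|n|^2)|w(n)|^2<\infty$. Testing $(-\Delta-E)\psi=\sum_nq_n\delta(\cdot-n)$ against a bump function at $n$ gives $|q_n|^2\leq C\int_{|x-n|<1/2}|\psi|^2$. Therefore
\begin{equation}
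\label{eq-weight}
\alpha\mbox{ bounded and }\;|X|\psi\in L^2\quad\Longrightarrow\quad w\in\ell^2_1\;.
\end{equation}

\subsection{Spectral averaging and a zero-one law}

In both theorems the law $\mu$ of $D_0$ is absolutely continuous on the unit circle $\SM^1$. For $M\geq1$ set
$$
\Aa_M\;=\;\big\{\zeta\in\SM^1\;:\;\mu(\{\zeta':|\zeta'-\zeta|\leq t\})\geq t/M\;\mbox{ for all }0<t\leq1\big\}\;,
$$
and $\Aa=\bigcup_M\Aa_M$. Lebesgue's differentiation theorem gives $\mu(\Aa)=1$.

Let $\Vv$ be either $\ell^2$ or $\ell^2_1$. Call $E$ a {\it binding energy} for $\Vv$ if the following event has positive probability: there are $\zeta\in\Aa$ and $w\in\Vv$ with $w(0)\neq0$ such that $DSw=w$ holds after $D_0$ is replaced by $\zeta$. This event does not depend on $D_0$. Sets defined in this way by the existence of a solution are projections of Borel sets, also jointly in $E$ and $\lambda$. They are therefore measurable for the completed measures, to which we apply Fubini's theorem.

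\begin{proposi}
\label{prop-binding}
{\rm (i)} If almost no $E>\pi^2$ is binding for $\Vv$, then almost surely $H_\alpha$ has no eigenfunction with eigenvalue above $\pi^2$ for which the vector $w$ of \eqref{eq-w} lies in $\Vv$.

\noindent {\rm (ii)} If $E$ is binding for $\Vv$, then almost surely $\delta_y\in(1-DS)\Vv$ for all $y\in\ZM^d$.
\end{proposi}

\pf (i) By stationarity it suffices to exclude such eigenfunctions with $q_0=1$. For almost every choice of $(\alpha_n)_{n\neq0}$, the set $N$ of energies $E>\pi^2$ at which the above event occurs is a null set. Fix such a choice. Let $B_M$ be the set of values $\alpha_0$ with $D_0\in\Aa$ for which there is an eigenfunction of the kind to be excluded, with $q_0=1$ and $\|\psi\|\leq M$. Its eigenvalue lies in $N$. For two such triples $(\alpha_0,E,\psi)$ and $(\alpha_0',E',\psi')$, Parseval's identity and \eqref{eq-psiq} give
$$
\alpha_0-\alpha_0'\;=\;\langle q',\alpha q\rangle-\langle\alpha'q',q\rangle
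\;=\;\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d}\,(Q^E-Q^{E'})\,\overline{\hat q'}\,\hat q
\;=\;(E-E')\,\langle\psi',\psi\rangle\;.
$$
Thus $B_M$ is the image of a subset of $N$ under a Lipschitz map, and is a null set. Since $\alpha_0$ has a density and $\mu(\Aa)=1$, this proves (i).

(ii) On the event in the definition, $D_0\neq\zeta$ almost surely and
\begin{equation}
\label{eq-zeta}
(1-DS)w\;=\;(1-D_0/\zeta)\,w(0)\,\delta_0\;.
\end{equation}
So the event $A=\{\delta_0\in(1-DS)\Vv\}$ has positive probability. Fix all variables except one, say $D_y$. Suppose that $A$ occurs for two values $\zeta_1\neq\zeta_2$ of $D_y$, with solutions $w_1,w_2$. For an arbitrary value of $D_y$,
$$
(1-DS)w_i\;=\;\delta_0+(\zeta_i-D_y)\,t_i\,\delta_y\;,\qquad t_i=(Sw_i)(y)\;.
$$
If $t_1=0$, then $A$ occurs for all $D_y$. Otherwise the two coefficients of $\delta_y$ differ for all but at most one value of $D_y$, and an affine combination of $w_1$ and $w_2$ is a solution. Hence the indicator function of $A$ equals its average over $D_y$ almost surely, for each $y$. It then equals its average over any finite set of variables, and so it is almost surely constant. Thus $\PM(A)=1$, and stationarity completes the proof. \eop

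\subsection{Counting resonances}

In this subsection $W$ is any fixed unitary on $\ell^2$, the $D_n\in\SM^1$ are i.i.d. with an absolutely continuous law $\mu$, and $U=DW$. Assume that almost surely every $\delta_y$ lies in the range of $1-U$. This normal operator then has dense range and is injective, so there are unique $u_y\in\ell^2$ with
$$
(1-U)\,u_y\;=\;\delta_y\;.
$$
Expanding $\langle u_x,u_y\rangle=\langle u_x-\delta_x,u_y-\delta_y\rangle$ gives
\begin{equation}
\label{eq-herm}
u_y(x)+\overline{u_x(y)}\;=\;\delta_{x,y}\;.
\end{equation}
In particular $u_y(y)$ has real part $\frac12$. Hence there is a {\it resonant value} $D_y^*\in\SM^1$ with
$$
1/u_y(y)\;=\;1-D_y/D_y^*\;.
$$
If $W=S$ and $E$ is binding, then \eqref{eq-zeta} shows that
\begin{equation}
\label{eq-respos}
\PM(D_0^*\in\Aa)\;>\;0\;.
\end{equation}

Replace $D_y$ by an independent copy $D_y'$, keep the other variables, and mark the new quantities by a prime. With $\beta=1-D_y/D_y'$ and $\vartheta=D_0/D_0'$, one has $(1-U)u_0'=\vartheta\delta_0+\beta u_0'(y)\delta_y$. Therefore
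\begin{equation}
\label{eq-rankone}
u_0'\;=\;\vartheta\,u_0+\beta\,u_0'(y)\,u_y\;,\qquad\big(1-\beta u_y(y)\big)\,u_0'(y)\;=\;\vartheta\,u_0(y)\;.
\end{equation}
Note that $|1-\beta u_y(y)|=|u_y(y)|\,|D_y'-D_y^*|$.

\begin{proposi}
\label{prop-res}
For every $M\geq1$,
$$
\sum_{x\neq0}\;\EE\Big[\min\{1,|u_0(x)|\}\;;\;\|u_0\|\leq M,\;\|u_x\|\leq M,\;D_x^*\in\Aa_M\Big]\;\leq\;9\,M^5\;.
$$
\end{proposi}

\pf Suppose that the event in the term with index $x$ occurs and that $u_0(x)\neq0$. Resample $D_x$. With conditional probability at least $\min\{1,|u_0(x)|\}/M$ one has $|D_x'-D_x^*|\leq|u_0(x)|$. In that case \eqref{eq-rankone} gives $|u_0'(x)|\geq1/M$ and
$$
\|u_0'\|\;\leq\;M+2M|u_0'(x)|\;\leq\;3M^2\,|u_0'(x)|\;.
$$
As $u_0'$ has the law of $u_0$, the term with index $x$ is at most $9M^5\,\EE\big(|u_0(x)|^2/\|u_0\|^2\big)$. Now sum over $x$. \eop

\section{The long-range tail of the scattering operator}
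\label{sec-tail}

Let $E>\pi^2$ and $\kappa=(E-\pi^2)^{1/2}$. For a unit vector $\nu\perp e_1$, the point $k_\nu=\pi e_1+\kappa\nu$ lies on the two spheres $|k+g|^2=E$ with $g=0$ and $g=-2\pi e_1$. Fix a unit vector $\nu_0\perp e_1$ which is orthogonal to no lattice vector other than the multiples of $e_1$. Call $E$ {\it regular} if $k_{\nu_0}$ lies on no further sphere and $4E\neq|g|^2$ for all $g$. The equation $|k_{\nu_0}+g|^2=E$ reads $2\kappa\,\nu_0\cdot g=-|g|^2-2\pi g_1$, so all but countably many $E>\pi^2$ are regular.

From now on $E$ is regular. The constants $c,C>0$ may depend on $E$ and on the distributions, but not on the length scale $L$.

\subsection{Upper bound on the tail}

\begin{lemma}
\label{lem-tail}
For $L\geq1$ one has $\;\sum_x|S(x,0)|^2\min\{1,|x|^2/L^2\}\leq C\,L^{-3/2}$.
\end{lemma}

\pf On $[-\pi,\pi]^d$ write $Q^E=Q_1+Q_2$, where $Q_1=\sum_{g\in J}(|k+g|^2-E)^{-1}$ with $J$ finite, and $Q_2$ and its gradient are bounded. Then
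$$
|\partial_is|\;=\;\frac{2\,|\partial_iQ^E|}{1+(Q^E)^2}\;\leq\;C\left(1+\frac{|\partial_iQ_1|}{1+Q_1^2}\right).
$$
On a line parallel to $e_i$, the function $Q_1$ is rational of bounded degree, and $s$ extends smoothly across its poles. So the integral of $|\partial_is|$ over one period of such a line is bounded uniformly in the line.

Let $r_1\leq r_2$ be the two smallest of the numbers $\big||k+g|^2-E\big|$, $g\in J$. Then $|\nabla Q_1|\leq Cr_1^{-2}$, and $|Q_1|\geq1/(2r_1)$ if $r_1\leq r_2/(2|J|)$. In all cases, therefore, $|\nabla s|\leq C(1+r_2^{-2})$. As $4E\neq|g|^2$, any two spheres are disjoint or meet transversally. Hence $r_2\geq c\,{\rm dist}(k,Z)$, where $Z$ is a finite union of points if $d=2$ and of circles if $d=3$. For large $t$, the lines parallel to $e_i$ that meet $\{|\partial_is|>t\}$ pass within distance $Ct^{-1/2}$ of $Z$. They form a set of $(d-1)$-dimensional measure at most $Ct^{-1/2}$. Consequently, with all integrals over $[-\pi,\pi]^d$,
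\begin{equation}
\label{eq-level}
\int_{|\partial_is|>t}|\partial_is|\,dk\;\leq\;C\,t^{-1/2}\qquad\mbox{for all }t>0\;.
\end{equation}

For $p>0$ one has $|s(k+pe_i)-s(k)|\leq\min\{2,I_1+I_2\}$, where $I_1$ and $I_2$ are the integrals of $|\partial_is|$ over the parts of the segment on which $|\partial_is|\leq1/p$ and $|\partial_is|>1/p$ respectively. The square is at most $2I_1^2+4I_2$. The Cauchy-Schwarz inequality and \eqref{eq-level} give
$$
\int|s(k+pe_i)-s(k)|^2dk\;\leq\;4p\int|\partial_is|\min\{1,p|\partial_is|\}\,dk
\;\leq\;Cp\int_0^1\Big(\frac pt\Big)^{\frac12}dt\;\leq\;C\,p^{\frac32}\;.
$$
By Parseval's identity, $\sum_x|S(x,0)|^2|e^{\imath px_i}-1|^2\leq Cp^{3/2}$. Average over $p\in[0,1/L]$ and sum over $i$. \eop

\subsection{Damped scattering operators}

Let $W$ be a symmetric unitary on $\ell^2$ and $a$ a sequence with $\|a\|_\infty<1$. Set $\rho=(1-|a|^2)^{1/2}$ and
\begin{equation}
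\label{eq-Wa}
W^a\;=\;-\,\overline a+\rho\,W(1-aW)^{-1}\rho\;.
\end{equation}
The graph of $W^a$ is the image of the graph of $W$ under the map
\begin{equation}
\label{eq-graph}
(w,\tilde w)\;\longmapsto\;\big(\rho^{-1}(w-a\tilde w)\,,\;\rho^{-1}(\tilde w-\overline aw)\big)\;.
\end{equation}
This map acts site by site and preserves $|w(n)|^2-|\tilde w(n)|^2$. Hence $W^a$ is an isometry. It is symmetric by its Neumann series, and therefore unitary. The same description shows that $(W^a)^{a'}=W^{a+a'}$ if $a$ and $a'$ have disjoint supports.

For a real sequence $\chi$ of finite support, set
$$
\Ee_\chi(W)\;=\;\|[W,\chi]\|_{\rm HS}^2\;=\;\sum_{x,y}|W(x,y)|^2(\chi_x-\chi_y)^2\;.
$$
From now on $\xi=(\xi_n)$ denotes i.i.d. uniformly distributed points of $\SM^1$.

\begin{lemma}
\label{lem-mono}
For a symmetric unitary $W$ and $|z|<1$ one has $\EE\,\Ee_\chi(W^{z\xi})\leq\Ee_\chi(W)$.
\end{lemma}

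\pf First let $a$ equal $z\xi_y$ at one site $y$ and vanish elsewhere. For distinct $x,x'\neq y$,
$$
W^a(x,x')=W(x,x')+\frac{z\xi_y\,W(x,y)W(y,x')}{1-z\xi_yW(y,y)}\;,\qquad
W^a(x,y)=\frac{(1-|z|^2)^{\frac12}\,W(x,y)}{1-z\xi_yW(y,y)}\;.
$$
Put $p_x=|W(x,y)|^2=|W(y,x)|^2$, $T=\sum_{x\neq y}p_x=1-p_y$ and $\gamma=|z|^2/(1-|z|^2p_y)$. Expanding in powers of $\xi_y$ gives
$$
\EE|W^a(x,x')|^2\;=\;|W(x,x')|^2+\gamma\,p_xp_{x'}\;,\qquad\EE|W^a(x,y)|^2\;=\;(1-\gamma T)\,p_x\;.
$$
With sums over $x,x'\neq y$, the difference $\EE\,\Ee_\chi(W^a)-\Ee_\chi(W)$ thus equals
$$
\gamma\sum_{x,x'}p_xp_{x'}(\chi_x-\chi_{x'})^2-2\gamma T\sum_xp_x(\chi_x-\chi_y)^2
\;=\;-2\gamma\Big(\sum_xp_x(\chi_x-\chi_y)\Big)^2\;\leq\;0\;.
$$
Iteration proves the inequality for the restriction of $z\xi$ to any finite set. As the set increases to $\ZM^d$, the operators converge strongly to $W^{z\xi}$, and Fatou's lemma applies. \eop

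For the rest of this section, the $a_n$ are i.i.d., independent of $\xi$, and satisfy $|a_n|\leq r<1$. We set $W=S^a$ and $F=S(1-aS)^{-1}=(S^*-a)^{-1}$.

\begin{proposi}
\label{prop-upper}
Uniformly in $|z|<1$ and $L\geq1$,
$$
\sum_{|x|\geq L}\EE\,|W^{z\xi}(x,0)|^2\;\leq\;C\,L^{-3/2}\;.
$$
\end{proposi}

\pf From $[W,\chi]=-\rho F[S^*,\chi]F\rho$ and Lemma~\ref{lem-mono} one gets $\EE\,\Ee_\chi(W^{z\xi})\leq(1-r)^{-4}\Ee_\chi(S)$. By stationarity this reads
$$
\sum_x\EE|W^{z\xi}(x,0)|^2\,\|\chi_{\cdot+x}-\chi\|^2\;\leq\;C\sum_x|S(x,0)|^2\,\|\chi_{\cdot+x}-\chi\|^2\;.
$$
Choose $\chi_x=\max\{0,1-2|x|/L\}$. Then $\|\chi_{\cdot+x}-\chi\|^2$ equals $2\|\chi\|^2$ for $|x|\geq L$, and is at most $C\|\chi\|^2\min\{1,|x|^2/L^2\}$ for all $x$. Lemma~\ref{lem-tail} concludes the proof. \eop

\subsection{The averaged symbol}

The next lemma shows that averaging preserves the singularities of $s$.

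\begin{lemma}
\label{lem-symbol}
The operator $\EE F$ is the Fourier multiplier with symbol $m=s/(1-\sigma s)$, where $\sigma$ is a continuous periodic function with $|\sigma|\leq r$.
\end{lemma}

\pf Let $\Omega$ be the probability space of the sequences $a$, with shifts $(\tau_ya)_n=a_{n+y}$. By the spectral theorem, write $f\circ\tau_y=e^{\imath P\cdot y}f$ on $L^2(\Omega)$. The transformation $\Psi\mapsto\sum_xe^{-\imath k\cdot x}\Psi(\tau_{-x}a,x)$ decomposes $L^2(\Omega\times\ZM^d)$ into fibers $L^2(\Omega)$. On these, $a$ acts as multiplication by $a_0$ and $S$ acts as $s(k+P)$. Hence, for almost every $k$,
$$
m(k)\;=\;\big\langle1\,,\,s(k+P)\,f\big\rangle\;=\;s(k)\,\langle1,f\rangle\;,\qquad f\;=\;\big(1-a_0\,s(k+P)\big)^{-1}1\;.
$$
Let $S_k$ be equal to $s(k+P)$ on the centered functions and to zero on the constants. On the centered functions $P$ has absolutely continuous spectral measures, because those depending on finitely many variables are dense and are orthogonal to all but finitely many of their translates. Since $s$ is continuous off a null set, $k\mapsto S_k$ is strongly continuous by dominated convergence. Therefore
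$$
\sigma(k)\;=\;\langle1,f_1\rangle\;,\qquad f_1\;=\;(1-a_0S_k)^{-1}a_0\;,
$$
is continuous. From $f_1=a_0(1+S_kf_1)$ one obtains
$$
|\sigma|^2+\|S_kf_1\|^2\;=\;\|f_1\|^2\;\leq\;r^2\,(1+\|S_kf_1\|^2)\;,
$$
so $|\sigma|\leq r$. Finally, $(1-a_0S_k)f=1+m\,a_0$ and $S_k1=0$ imply $f=1+mf_1$. Thus $m=s(1+m\sigma)$. \eop

\subsection{Lower bound on the tail}

For a constant $b\geq2$ set
$$
X_L\;=\;\big\{x\in\ZM^d\;:\;|x_1|\leq bL^{\frac12},\;\;L/b\leq|x|\leq bL\big\}\;,\qquad h\;=\;L^{-\frac{d+1}2}\;.
$$
For large $L$, the cardinality $|X_L|$ is comparable to $L^{d-1/2}$. Let ${\sf x}$ denote a uniformly distributed point of $X_L$, independent of all other variables.

\begin{proposi}
\label{prop-lower}
There are $b\geq2$ and $c_0>0$ such that, for all sufficiently large $L$,
$$
\PM\big(|W({\sf x},0)|\geq c_0\,h\big)\;\geq\;c_0\;.
$$
\end{proposi}

\pf For a unit vector $\nu\perp e_1$, define the linear map
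$$
A\theta\;=\;L^{-\frac12}\theta_1\,e_1+L^{-1}\theta_2\,\nu+L^{-\frac12}\theta_3\,(e_1\times\nu)\;.
$$
For $d=2$, take $\nu=\nu_0$ and omit $\theta_3$ everywhere. At $k=k_\nu+A\theta$, the denominators $|k+g|^2-E$ with $g=0$ and $g=-2\pi e_1$ are
$$
\pm\,2\pi\theta_1L^{-\frac12}+(\theta_1^2+\theta_3^2+2\kappa\theta_2)L^{-1}+\theta_2^2L^{-2}\;.
$$
The remaining part of $Q^E$ is continuous at $k_{\nu_0}$, with some value $Q_0$. As $L\to\infty$ and $\nu\to\nu_0$ jointly, one finds for $\theta_1\neq0$
$$
Q^E(k_\nu+A\theta)\;\longrightarrow\;Q_0-\frac{\theta_1^2+\theta_3^2+2\kappa\theta_2}{2\pi^2\theta_1^2}\;.
$$
By Lemma~\ref{lem-symbol}, $m(k_\nu+A\theta)$ converges boundedly to an invertible M\"obius transform $m_\infty(\theta)$ of this limit. In particular, $m_\infty$ is not independent of $\theta_2$.

A bounded function whose Fourier transform is supported in $\{y_2=0\}$ is independent of $\theta_2$: after testing in the other variables it is a bounded polynomial in $\theta_2$. So there is $\varphi\in C_c^\infty(\{y_2\neq0\})$ with $\int m_\infty(\theta)\hat\varphi(-\theta)d\theta\neq0$. Poisson summation gives
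$$
\sum_x\EE F(x,0)\,e^{-\imath k_\nu\cdot x}\,\varphi(A^Tx)\;=\;\int_{\RM^d}\frac{d\theta}{(2\pi)^d}\;m(k_\nu+A\theta)\,\hat\varphi(-\theta)\;.
$$
By dominated convergence, for all large $L$ and all $\nu$ in a fixed neighborhood of $\nu_0$,
\begin{equation}
\label{eq-tube}
\sum_{x\,:\,A^Tx\,\in\,{\rm supp}\,\varphi}|\EE F(x,0)|\;\geq\;c\;.
\end{equation}
For a suitable $b$, all points in this sum lie in $X_L$. If $d=3$, they satisfy $|x\cdot\nu|\geq cL$ and $|x\cdot(e_1\times\nu)|\leq CL^{1/2}$. A given $x$ then occurs only for a set of directions $\nu$ of length at most $CL^{-1/2}$, and we integrate \eqref{eq-tube} over $\nu$. In both dimensions we obtain
$$
\sum_{x\in X_L}|\EE F(x,0)|\;\geq\;c\,L^{\frac{d-2}2}\;.
$$
As $|W(x,0)|\geq(1-r^2)|F(x,0)|$ for $x\neq0$, this gives $\EE|W({\sf x},0)|\geq ch$. Proposition~\ref{prop-upper} with $z=0$ gives $\EE|W({\sf x},0)|^2\leq CL^{-3/2}/|X_L|\leq Ch^2$. The claim follows from the Paley-Zygmund inequality. \eop

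\section{Absence of eigenvalues}
\label{sec-proofs}

\subsection{Set-up for Theorem~\ref{theo-Cauchy}}

By Proposition~\ref{prop-binding}(i), it suffices to show that no regular energy is binding for $\ell^2$. Suppose that $E$ is regular and binding.

Given $v_n$, the law of $\alpha_n$ is the harmonic measure of the lower half-plane seen from $v_n-\imath\varepsilon$. The map $\alpha\mapsto(\alpha+\imath)/(\alpha-\imath)$ sends this half-plane to the unit disc. Let $a_n$ be the image of $v_n-\imath\varepsilon$. Then $|a_n|\leq r<1$ because $v_n$ is bounded. By conformal invariance of harmonic measure,
$$
D_n\;=\;\frac{a_n+\xi_n}{1+\overline{a_n}\,\xi_n}\;,
$$
with $\xi$ uniform and independent of $a$. Set $W=S^a$ and $U=\xi W$. By \eqref{eq-graph},
$$
(1-U)\,\rho^{-1}(1-aS)\;=\;\rho^{-1}(1+\overline a\,\xi)\,(1-DS)\;.
$$
Proposition~\ref{prop-binding}(ii) therefore shows that the solutions $u_y\in\ell^2$ of $(1-U)u_y=\delta_y$ exist almost surely. Proposition~\ref{prop-res} applies conditionally on $a$, with $\xi$ in place of $D$. For the uniform law, $\Aa_M=\SM^1$ once $M\geq\pi$.

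Take $b$ and $c_0$ from Proposition~\ref{prop-lower}. For $|z|<1$ define $G^z=(1-zU)^{-1}$ and
$$
f(z)\;=\;(UG^z)({\sf x},0)\;.
$$
Then $|f(0)|=|W({\sf x},0)|$ and $zf(z)=G^z({\sf x},0)$. By \eqref{eq-Wa}, $(1-|z|^2)|f(z)|=|W^{z\xi}({\sf x},0)|$. So Proposition~\ref{prop-upper} gives
\begin{equation}
\label{eq-apriori}
(1-|z|)^2\;\EE|f(z)|^2\;\leq\;C\,h^2\;.
\end{equation}

\subsection{A maximal estimate}

For $t>1$ let $\Gamma_t=\{z:|1-z|<t(1-|z|)\}$, a cone in the disc with vertex $1$. One has
$$
G^z(x,y)-u_y(x)\;=\;(1-z)\,\big\langle u_x\,,\,(1-U)G^z\,u_y\big\rangle\;,
$$
and $\|(1-U)G^z\|\leq1+|1-z|/(1-|z|)$. Hence
\begin{equation}
\label{eq-cone}
|G^z(x,y)-u_y(x)|\;\leq\;30\,(1-|z|)\,\|u_x\|\,\|u_y\|\;,\qquad z\in\Gamma_5\;.
\end{equation}
The next proposition removes the factor $(1-|z|)^2$ from \eqref{eq-apriori} on the event that both sites are localized and weakly coupled. The reason is that both can then be tuned to resonance at the same time.

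\begin{proposi}
\label{prop-max}
Let $M\geq\pi$, and let $\Gg$ be the event that $\|u_0\|\leq M$, $\|u_{\sf x}\|\leq M$ and $|u_0({\sf x})|\leq h$. There is a constant $C_M$ such that, for large $L$,
$$
\EE\Big[\sup_{z\in\Gamma_2}|f(z)|^2\;;\;\Gg\Big]\;\leq\;C_M\,h^2\,\log L\;.
$$
\end{proposi}

\pf We first show that
\begin{equation}
\label{eq-pointwise}
\EE\big[|f(z)|^2\,;\,\Gg\big]\;\leq\;C_M\,h^2\;,\qquad z\in\Gamma_5\setminus\{0\}\;.
\end{equation}
Write $\eta=1-|z|$. If $\eta\leq h$, then \eqref{eq-cone} gives the deterministic bound $|f(z)|\leq62M^2h$ on $\Gg$.

Let $\eta>h$, and fix a configuration in $\Gg$ with ${\sf x}=x$. Replace $\xi_0$ and $\xi_x$ by independent copies, mark the new quantities by a prime, and set $\beta=1-\xi/\xi'$. Then $1-zU'=(\xi'/\xi)(1-zU-\beta)$. Restrict the resolvent identity to the two sites and apply Cramer's rule. This gives $|f(z)|=|\Delta|\,|f'(z)|$, where $f'$ is the resampled function and
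$$
\Delta\;=\;\big(1-\beta_0G^z(0,0)\big)\big(1-\beta_xG^z(x,x)\big)-\beta_0\beta_x\,G^z(0,x)\,G^z(x,0)\;.
$$
For $y\in\{0,x\}$, the variable $\beta_y$ is uniform on the circle $|1-\beta|=1$, which contains $1/u_y(y)$. With conditional probability at least $(\eta/\pi)^2$, therefore, $|\beta_y-1/u_y(y)|\leq\eta$ at both sites. In that case \eqref{eq-cone} gives $|1-\beta_yG^z(y,y)|\leq61M^2\eta$. Moreover $|u_x(0)|=|u_0(x)|\leq\eta$ by \eqref{eq-herm}, so both off-diagonal entries of $G^z$ are at most $31M^2\eta$ in modulus. Hence $|\Delta|\leq CM^4\eta^2$ in that case. Writing $\EE'$ for the average over the two new variables, we conclude that on $\Gg$
$$
|f(z)|^2\;\leq\;C\,M^8\,\eta^2\;\EE'|f'(z)|^2\;.
$$
As $f'$ has the law of $f$, the bound \eqref{eq-apriori} now proves \eqref{eq-pointwise}.

For $z\in\Gamma_2$, the disc of radius $\eta/2$ around $z$ lies in $\Gamma_5$, and its points $\zeta$ satisfy $\eta/2<1-|\zeta|<3\eta/2$. If $\eta>h$, the mean value inequality gives
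$$
|f(z)|^2\;\leq\;C\int_{\Gamma_5\cap\{1-|\zeta|>h/2\}}\frac{|f(\zeta)|^2}{(1-|\zeta|)^2}\;d^2\zeta\;.
$$
The integral of $(1-|\zeta|)^{-2}$ over this region is at most $C\log L$. Combining this with \eqref{eq-pointwise} and the deterministic bound for $\eta\leq h$ finishes the proof. \eop

\subsection{Conclusion of the proof of Theorem~\ref{theo-Cauchy}}

Choose $\tau>0$ with $3\tau<c_0$ and $24\pi\tau\leq1$. Then choose $M\geq\pi$ with $\PM(\|u_0\|>M)\leq\tau^2$. For $L=(2b^2)^j$, $j\geq1$, the sets $X_L$ are disjoint. By Proposition~\ref{prop-res} there are thus infinitely many $j$ for which
$$
|X_L|\;\EE\big[\min\{1,|u_0({\sf x})|\}\,;\,\|u_0\|\leq M,\,\|u_{\sf x}\|\leq M\big]\;\leq\;\frac1j\;.
$$
Take such a $j$, sufficiently large, and consider the event
$$
\Gg_1\;=\;\Big\{\|u_0\|\leq M,\;\;\|u_{\sf x}\|\leq M,\;\;|u_0({\sf x})|\leq j^{-\frac12}h,\;\;\sup_{\Gamma_2}|f|\leq jh\Big\}\;.
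$$
One has $|X_L|\,h\geq c$ and $\log L\leq Cj$. Markov's inequality and Proposition~\ref{prop-max} give
$$
1-\PM(\Gg_1)\;\leq\;2\tau^2+C\,j^{-\frac12}+C_M\,j^{-1}\;\leq\;3\tau^2\;.
$$

For $\theta\in\SM^1$, the substitution $\xi\mapsto\theta\xi$ preserves the probability and changes $|f(z)|$ into $|f(\theta z)|$. Hence the set of $\theta$ with $({\sf x},a,\theta\xi)\notin\Gg_1$ has expected normalized length at most $3\tau^2$. With probability at least $1-3\tau$, its normalized length is less than $\tau$. Fix such a configuration. There is a compact set $K\subset\SM^1$ of normalized length at least $1-\tau$ such that $({\sf x},a,\theta\xi)\in\Gg_1$ for all $\theta\in K$. Following Privalov's classical construction, consider the open set
$$
O\;=\;\bigcup_{\theta\in K}\theta\,\Gamma_2\;=\;\big\{z\,:\,{\rm dist}(z,K)<2(1-|z|)\big\}\;,
$$
which contains $0$. On $O$ one has $|f|\leq jh$. By \eqref{eq-cone}, applied to the rotated configurations, also $|zf(z)|\leq j^{-1/2}h+30M^2(1-|z|)$ on $O$.

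Let $\omega(z)$ be the Poisson integral of the indicator function of $\SM^1\setminus K$. At a point $z\in\partial O$ with $\eta=1-|z|>0$, one has ${\rm dist}(z,K)=2\eta$. So the open arc of length $2\eta$ centered at $z/|z|$ misses $K$. The Poisson kernel is at least $1/(4\eta)$ on this arc, whence $\omega(z)\geq1/(4\pi)$. It follows that the subharmonic function
$$
\log|f(z)|-\log\big(j^{-\frac12}h\big)-6\pi\,\omega(z)\,\log j
$$
has a non-positive upper limit at every point of $\partial O$, whether inside the disc or on $\SM^1$. The maximum principle and $\omega(0)\leq\tau$ yield
$$
|W({\sf x},0)|\;=\;|f(0)|\;\leq\;j^{-\frac12+6\pi\tau}\,h\;\leq\;j^{-\frac14}\,h\;.
$$
This holds with probability at least $1-3\tau>1-c_0$, for arbitrarily large $j$. It contradicts Proposition~\ref{prop-lower}, and Theorem~\ref{theo-Cauchy} is proved. \eop

\subsection{Decay at binding energies}

We turn to Theorem~\ref{theo-bounded}. Let $\Vv=\ell^2$ if $d=3$, and $\Vv=\ell^2_1$ if $d=2$. From here on $U=DS$, and $u_y$ solves $(1-DS)u_y=\delta_y$.

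\begin{lemma}
\label{lem-decay}
If $E$ is binding for $\Vv$, then for every choice of $b$,
$$
\lim_{L\to\infty}\PM\big(|u_0({\sf x})|>L^{-\frac15}h\big)\;=\;0\;.
$$
\end{lemma}

\pf Let $d=2$. Then $u_0\in\ell^2_1$ almost surely by Proposition~\ref{prop-binding}(ii). The proportion of $x\in X_L$ with $|u_0(x)|>L^{-17/10}$ is at most $CL^{-1/10}\sum_x|x|^2|u_0(x)|^2$, which tends to zero almost surely.

Let $d=3$, so that $L^{-1/5}h=L^{-11/5}$. By \eqref{eq-respos} there is $M_0$ such that the events $\Bb_x=\{\|u_x\|\leq M_0,\;D_x^*\in\Aa_{M_0}\}$ have a probability $p>0$. For $M\geq M_0$, Proposition~\ref{prop-res} gives
$$
\PM\big(|u_0({\sf x})|>L^{-\frac{12}5},\;\Bb_{\sf x}\big)\;\leq\;\PM(\|u_0\|>M)+C\,M^5L^{\frac{12}5-\frac52}\;.
$$
Letting first $L$ and then $M$ tend to infinity,
\begin{equation}
\label{eq-onB}
\lim_{L\to\infty}\PM\big(|u_0({\sf x})|>L^{-\frac{12}5},\;\Bb_{\sf x}\big)\;=\;0\;.
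\end{equation}

It remains to remove $\Bb_{\sf x}$. Fix all variables except $D_y$. By \eqref{eq-rankone}, $|u_0(x)|=|l_1(D_y)/l_2(D_y)|$ for almost every $D_y$, with affine functions $l_1,l_2$. If $l$ is affine, $\zeta,\zeta'\in\SM^1$ and $|l(\zeta)|>t\,|l(\zeta')|$ with $t>1$, then $\zeta'$ lies within distance $2/(t-1)$ of the zero of $l$. As $\mu$ has no atoms, resampling $D_y$ therefore gives
\begin{equation}
\label{eq-stable}
\lim_{t\to\infty}\PM\big(|u_0(x)|>t\,|u_0'(x)|\big)\;=\;0\;,
\end{equation}
uniformly in $x$ and $y$. By iteration, the same holds when any fixed number of variables is resampled.

Let $\tau>0$. By backward martingale convergence and Kolmogorov's zero-one law, there is a finite set $B$ such that $\PM(\Bb_0\,|\,(D_n)_{n\notin B})\geq p/2$ with probability at least $1-\tau$. Let $D'$ be obtained by resampling the variables in ${\sf x}+B$. Then
\begin{align*}
\frac p2\Big(\PM\big(|u_0({\sf x})|>L^{-\frac{11}5}\big)-\tau\Big)
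&\;\leq\;\PM\big(|u_0({\sf x})|>L^{-\frac{11}5},\;D'\in\Bb_{\sf x}\big)\\
&\;\leq\;\PM\big(|u_0({\sf x})|>L^{\frac15}|u_0'({\sf x})|\big)\\
&\qquad+\;\PM\big(|u_0'({\sf x})|>L^{-\frac{12}5},\;D'\in\Bb_{\sf x}\big)\;.
\end{align*}
The last two terms tend to zero by \eqref{eq-stable} and \eqref{eq-onB}, and $\tau$ is arbitrary. \eop

\subsection{Conclusion of the proof of Theorem~\ref{theo-bounded}}

Fix a regular $E$, and let $\Lambda$ be the set of $\lambda\in\RM$ for which $E$ is binding for $\Vv$. We show that $\Lambda$ is a null set. By Fubini's theorem, the binding energies above $\pi^2$ then form a null set for almost every $\lambda$. The theorem follows from Proposition~\ref{prop-binding}(i) and \eqref{eq-weight}.

Suppose that $\Lambda$ has positive measure. Near a point of density of $\Lambda$ there is $\lambda_0$ with ${\rm Im}\,\lambda_0<0$ whose harmonic measure $\omega$ on $\RM$ satisfies $\omega(\Lambda)>0.96$. Set
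$$
D_n(\lambda)\;=\;\frac{v_n+\lambda+\imath}{v_n+\lambda-\imath}\;,\qquad
f(\lambda)\;=\;\big(S\,(1-D(\lambda)S)^{-1}\big)({\sf x},0)\;.
$$
For ${\rm Im}\,\lambda<0$ one has $\|D(\lambda)\|<1$, so $f$ is analytic there. Apply Proposition~\ref{prop-lower} with $a=D(\lambda_0)$. This fixes $b$, and gives for large $L$
\begin{equation}
\label{eq-start}
\PM\big(|f(\lambda_0)|\geq c_0h\big)\;\geq\;c_0\;.
\end{equation}

The operator $(1-D(\lambda)S)^{-1}$ has positive real part. By polarization, $f$ is a linear combination of four analytic functions with non-negative real part, whose values at $\lambda_0$ are bounded by a deterministic constant. After a conformal map to the disc, each such function $f_i$ lies in the Hardy space $H^{1/2}$, with $\int|f_i|^{1/2}d\omega\leq\sqrt2\,|f_i(\lambda_0)|^{1/2}$. Functions in $H^{1/2}$ have non-tangential boundary values and satisfy Jensen's inequality \cite[Chapters 2 and 3]{Dur}. Thus
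\begin{equation}
\label{eq-Jensen}
\log|f(\lambda_0)|\;\leq\;\int\log|f|\;d\omega\;,\qquad\int\log^+|f|\;d\omega\;\leq\;C\;.
\end{equation}

Next we identify the boundary values on $\Lambda$. Let $\lambda\in\Lambda$, so that $u_0$ exists almost surely for $D=D(\lambda)$. For $0<\eta\leq1$, the operator $D^\eta=D(\lambda-\imath\eta)$ satisfies $\|D^\eta-D\|\leq2\eta$ and $\|D^\eta\|\leq1-c\eta$, with $c$ depending on $\lambda$. The vectors
$$
(1-D^\eta S)^{-1}\delta_0\;=\;u_0+(1-D^\eta S)^{-1}(D^\eta-D)S\,u_0
$$
are therefore bounded as $\eta\downarrow0$. Every weak limit point solves $(1-DS)w=\delta_0$ and hence equals $u_0$. So $|f(\lambda-\imath0)|=|(Su_0)({\sf x})|=|u_0({\sf x})|$ almost surely.

By Lemma~\ref{lem-decay} and dominated convergence, the $\omega$-measure of the set of $\lambda\in\Lambda$ with $|f(\lambda-\imath0)|>L^{-1/5}h$ tends to zero in expectation. With probability tending to one, therefore, $|f|\leq L^{-1/5}h$ on a set of $\omega$-measure at least $0.95$. Since $h\geq L^{-2}$, the bounds \eqref{eq-Jensen} then give
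$$
|f(\lambda_0)|\;\leq\;C\,\big(L^{-\frac15}h\big)^{0.95}\;\leq\;C\,L^{-0.09}\,h\;.
$$
This contradicts \eqref{eq-start} and completes the proof. \eop

\end{document}
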